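\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[margin=0.95in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bbC}{\mathbb{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\db}{\overline{\partial}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Mat}{Mat}
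\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Hermite--Einstein metrics for cocycle deformations]{The Donaldson--Uhlenbeck--Yau theorem for cocycle deformations of K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{46L87, 58B34, 53C07, 14A22, 16T05}

\begin{abstract}
We prove that a holomorphic vector bundle on a unitary cocycle deformation of a compact K\"ahler manifold admits a Hermite--Einstein metric if and only if it is polystable. No covariance is assumed on the bundle, and the result covers the noncommutative complex tori of every dimension. For deformations of polarized manifolds, we show that stability is an algebraic condition on Hilbert functions of graded modules over the twisted homogeneous coordinate ring. As an application, we obtain non-flat instantons of rank one on the toric deformations of the projective plane.
\end{abstract}
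\maketitle

\section{Introduction}

Holomorphic vector bundles have been studied in noncommutative geometry for more than twenty years. On the irrational two-tori they were introduced in \cite{PS} and classified in \cite{Po}, and the classification matches the constant curvature connections of Connes and Rieffel \cite{CR}. General theories of complex and K\"ahler structures are developed in \cite{KLvS}, \cite{BS} and \cite{OB}, and Chern connections in \cite{BM}. In higher dimensions, noncommutative Yang--Mills connections have been obtained by explicit constructions and by deformation theory, for which we refer to \cite{NS}, \cite{KKO}, \cite{CLS} and \cite{BLvS}. A noncommutative moment map formalism containing the Hermite--Einstein equation appears in \cite{BK}; see also \cite{HKKP}.

In the classical theory, each Hermitian metric on a holomorphic bundle has a Chern connection, and the central existence theorem decides when there is a canonical one. By the work of Narasimhan--Seshadri \cite{NSe}, Donaldson \cite{Do1,Do2} and Uhlenbeck--Yau \cite{UY}, a holomorphic bundle on a compact K\"ahler manifold has a Hermite--Einstein metric exactly when it is polystable. For the irrational two-tori, the corresponding statement can be read off from \cite{CR,PS,Po}. We know of no existence theorem for arbitrary stable bundles on noncommutative K\"ahler manifolds of higher dimension.

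Our setting is that of Bhowmick and Ghosh \cite{BG}. Let a compact Lie group $G$ act by holomorphic isometries on a compact K\"ahler manifold $X$, and let $\gamma$ be a unitary $2$-cocycle on the Hopf $\ast$-algebra $\bbC[G]$. It is shown in \cite{BG} that complex and K\"ahler structures can be twisted by $\gamma$, so that one has a noncommutative K\"ahler manifold $X_\gamma$. It is also shown there that the Chern connection of a twisted \emph{covariant} bundle is the twist of the original Chern connection. However, holomorphic bundles on $X_\gamma$ need not be covariant, and those which are not cannot be reached by twisting. This leads to the following question.

\smallskip
\noindent\emph{Which holomorphic vector bundles on $X_\gamma$ admit a Hermite--Einstein metric?}
\smallskip

We answer it for every $X$, $G$ and $\gamma$. Theorem \ref{thm:main} states that
\begin{equation}\label{eq:intro}
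E \text{ admits a Hermite--Einstein metric}\quad\Longleftrightarrow\quad E\text{ is polystable},
\end{equation}
and that semistability is equivalent to the existence of approximate solutions. Here stability is tested on holomorphic submodules of finite energy, which for trivial $\gamma$ correspond to the saturated coherent subsheaves by \cite{UY}. Our second main result, Theorem \ref{thm:mumford}, removes the analysis from this condition when $X$ has a $G$-equivariant polarization. In that case $E$ defines a graded module $M$ over the twisted homogeneous coordinate ring, and $E$ is stable if and only if the Hilbert functions of the submodules of $M$ satisfy Mumford's slope inequality. This is the kind of stability used in noncommutative projective geometry (\cite{AZ}, \cite{NeSt}).

Let us describe the proofs. We use the continuity method of \cite{UY}, in the form of \cite{LT}, and the divided differences of Simpson \cite{Si}. The fibres of our bundles are modules over a $C^*$-algebra which is in general infinite dimensional, and so three steps of the classical argument must be replaced.

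Firstly, the gradient estimate cannot be obtained by a blow-up argument. We prove it by a maximum principle for states, modelled on the form of Calabi's estimate given in \cite{PSS}.

Secondly, the operator norm is not controlled by the trace, so a metric could degenerate on a projection of arbitrarily small trace. We exclude this by a De Giorgi iteration.

Thirdly, the regularity theorem of \cite{UY} for weakly holomorphic subbundles is not available. Instead we prove a second order upper bound for the Bergman kernel which is uniform along the continuity path (Proposition \ref{prop:bergman}). It produces the destabilizing submodule directly. For a fixed metric on a classical bundle, the coefficients in this bound are those found in \cite{Ti,Lu,Wa}. Bergman kernels were used in a different way to study the classical correspondence in \cite{Wa} and \cite{HK}.

The theorem applies to the noncommutative complex tori and to all the toric deformations \cite{CL} of K\"ahler manifolds by tori acting holomorphically. It yields the Bogomolov inequality on $X_\gamma$. On a toric deformation of a polarized manifold, every bundle of rank one turns out to be stable, and this gives instantons on the deformed projective plane with no classical counterpart. We do not treat the Heckenberger--Kolb calculi, and in the absence of a polarization we do not give an algebraic description of stability.

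Section \ref{sec:prelim} contains the definitions. A perturbed equation is solved in Section \ref{sec:pert}, and \eqref{eq:intro} is proved in Section \ref{sec:main}. Section \ref{sec:pol} deals with the polarized case and with examples. The linear analysis on $X_\gamma$ and the Bergman kernel estimate are proved in two appendices.

\section{Preliminaries}\label{sec:prelim}

Throughout, $(X,\omega)$ is a compact connected K\"ahler manifold of complex dimension $n\geq1$, and $G$ is a compact Lie group acting on $X$ by holomorphic isometries. We put
\[
\omega=i g_{j\bar l}\,dz^j\wedge d\bar z^l,\qquad dV=\frac{\omega^n}{2^nn!},\qquad V=\int_XdV,\qquad \Delta=-g^{j\bar l}\partial_j\partial_{\bar l}.
\]
Formulas with indices are evaluated at the centre of normal coordinates, and repeated indices are summed.

\subsection{Cocycle deformations}

Let $\gamma$ be a unitary $2$-cocycle on the Hopf $\ast$-algebra $A=\bbC[G]$ of representative functions, and let $\Gamma$ be the twisting functor (see \cite[Section 3]{BG}). Twisting $A$ as a left comodule $\ast$-algebra over itself gives a $\ast$-algebra with product $a\cdot b=\gamma(a_{(1)}\otimes b_{(1)})a_{(2)}b_{(2)}$. The group $G$ acts on it by right translations $\alpha_g$. We need only the following facts about $\gamma$.

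\begin{prop}[\cite{HLS,Was,BDV}]\label{prop:N}
This $\ast$-algebra has a $G$-equivariant $C^*$-completion $N$ such that:
\begin{enumerate}
\item $N^G=\bbC$, and the invariant state $\tr=\int_G\alpha_g\,dg$ is a faithful trace;
\item for each irreducible unitary representation $\pi$, the $\pi$-isotypic subspace of $N$ is spanned by the entries of a unitary $u^\pi\in\Mat_{\dim\pi}(N)$ with $\alpha_g(u^\pi)=u^\pi\pi(g)$.
\end{enumerate}
\end{prop}

A locally finite $G$-module $Y$ is a left $A$-comodule via $\delta(y)(g)=g^{-1}y$. The map $\delta$ identifies $\Gamma(Y)$ with $(N\otimes Y)^G$. It carries twisted products and involutions to the ordinary ones on the tensor product, and a twisted map $\Gamma(f)$ to $\mathrm{id}\otimes f$. Hence the smooth completion of the twisted calculus of \cite{BG} consists of the invariant smooth $N$-valued forms:
\[
\Omega^{(p,q)}_\gamma=\Omega^{(p,q)}(X;N)^G,\qquad B_\gamma=\Omega^{(0,0)}_\gamma=C^\infty(X;N)^G .
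\]
The operators $\partial$ and $\db$ act in the variable $X$. We refer to this calculus as $X_\gamma$. The unnormalized extension of $\tr$ to $\Mat_m(N)$ is also denoted by $\tr$, and for $a\in\Mat_m(B_\gamma)$ we set
\[
\tau(a)=V^{-1}\int_X\tr a\,dV,\qquad \|a\|_q=\tau(|a|^q)^{1/q},\qquad \|a\|_\infty=\sup_x\|a(x)\| .
\]
For tensors, $\|\cdot\|_2^2$ includes a sum over the components.

\subsection{Holomorphic bundles and Chern connections}

We work with right modules. The left-handed version is obtained by replacing $N$ with its opposite algebra.

\begin{definition}
A holomorphic vector bundle on $X_\gamma$ is a module $E=PB_\gamma^m$, where $P\in\Mat_m(B_\gamma)$ is a nonzero projection, together with a $\db$-connection $\db_E=P\db+\beta$ of square zero, where $\beta\in P\Mat_m(\Omega^{(0,1)}_\gamma)P$. A Hermitian metric on $E$ is an inner product $\xi^*h\eta$, where $h$ is a positive invertible element of $\End E=P\Mat_m(B_\gamma)P$.
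\end{definition}

We write $1$ for the unit of $\End E$ and call $h=1$ the \emph{standard metric}. Any given metric can be made standard by conjugating $\db_E$ with $h^{1/2}$. The adjoint for $h$ is $a^\dagger=h^{-1}a^*h$, and a subscript $h$ on a norm means that this adjoint is used.

The module $E$ consists of the invariant sections of a bundle $\cE$ on $X$ with fibres $P(x)N^m$. Thus the usual tensor calculus, coupled to the Levi-Civita connection of $X$, applies to $E$. The Chern connection $\nabla^0$ of the standard metric is the restriction of $d+\vartheta$, where $\vartheta=\beta-\beta^*+[P,dP]$. This is a unitary connection on the free module and it commutes with $P$. The Chern connection $\nabla$ of $h$, its curvature $F_{j\bar l}=[\nabla_j,\nabla_{\bar l}]$ and its mean curvature $K_h=F_{j\bar j}$ are given by
\begin{equation}\label{eq:chern}
\begin{gathered}
\nabla_{\bar j}=\nabla^0_{\bar j},\qquad \nabla_j=\nabla^0_j+T_j,\qquad T_j=h^{-1}\nabla_j^0h,\\
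F_{j\bar l}=F^0_{j\bar l}-\nabla_{\bar l}T_j,\qquad K_h=K_0-\nabla_{\bar j}T_j .
\end{gathered}
\end{equation}
Here $F^0$ and $K_0$ belong to the standard metric. The curvature has type $(1,1)$, and $F_{j\bar l}^\dagger=F_{l\bar j}$. We write $\db a$ for the form with components $\nabla_{\bar j}a$, and we put $\Box_h=-\frac12(\nabla_j\nabla_{\bar j}+\nabla_{\bar j}\nabla_j)$. For the standard metric we write $\Box$.

By the usual Chern--Weil argument, the classes $\ch_k(E)=[\tr(iF/2\pi)^k/k!]$ do not depend on $h$. Neither do the rank $r=\tau(1)$, the degree $\deg E=\tau(K_h)$ and the slope $\mu=\deg E/r$. The rank is a positive real number. For $n\geq2$ there is a constant $c_n>0$, depending only on $X$, with
\begin{equation}\label{eq:c2}
\int_X\tr(iF\wedge iF)\wedge\omega^{n-2}=c_n\big(\|K_h\|_{2,h}^2-\|F\|_{2,h}^2\big).
\end{equation}
So $\|F\|^2_{2,h}-\|K_h\|^2_{2,h}$ is independent of $h$. For $n=1$ this difference is zero.

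\begin{definition}
The metric $h$ is Hermite--Einstein if $K_h=\mu$.
\end{definition}

\begin{example}\label{ex:cov}
A $G$-equivariant holomorphic bundle $E_0$ on $X$ is a smooth equivariant summand of a trivial bundle $X\times\bbC^m$, with $G$ acting linearly on $\bbC^m$. Multiplication by the unitaries $u^\pi$ identifies the invariant sections of $\bbC^m\otimes N$ with $B_\gamma^m$. Hence the invariant sections of $E_0\otimes N$ form a holomorphic bundle $\Gamma(E_0)$ on $X_\gamma$. For an invariant metric on $E_0$, its Chern connection is $\nabla\otimes\mathrm{id}$, as in \cite[Section 5]{BG}.
\end{example}

\subsection{Function spaces}

Let $\cM$ be the von Neumann algebra generated by $B_\gamma$ on $L^2(\tau)$. Its elements are invariant measurable functions on $X$. Let $W$ be the completion of $B_\gamma$ for the norm $(\|a\|_2^2+\|da\|_2^2)^{1/2}$, and put $\cW=W\cap\cM$. This is a $\ast$-algebra on which $d$ satisfies the Leibniz rule. It is inverse closed in $\cM$, as one sees from the Neumann series of a positive invertible element; the same holds for matrices.

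We use the same letters for the corresponding completions of $\End E$. We fix $0<\alpha<1$ and write $C^{k,\alpha}$ for the invariant endomorphisms of $\cE$ of that H\"older class in the operator norm. The next lemma is proved in Appendix \ref{app:lin}.

\begin{lem}\label{lem:lin}
\begin{enumerate}
\item The inclusion $W\subset L^2$ is compact. There are $q>2$ and $C$ such that $\|a\|_q^2\leq C(\|a\|_2^2+\|\db a\|_2^2)$ for all self-adjoint $a\in\End E$.
\item The inclusions $C^{k+1,\alpha}\subset C^{k,\alpha}$ are compact, and $1+\Box:C^{k+2,\alpha}\to C^{k,\alpha}$ is an isomorphism. Moreover, $\|a\|_{C^{1,\alpha}}\leq C(\|\Box a\|_\infty+\|a\|_{C^1})$.
\item The kernel of $\Box$ is the finite dimensional $C^*$-algebra of parallel elements of $\End E$. If $a\in L^2$ is self-adjoint and $\tau(a\Box u)=0$ for all self-adjoint $u\in\End E$, then $a\in\ker\Box$.
\end{enumerate}
\end{lem}

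\subsection{Subsheaves and stability}

For an idempotent $p\in\Mat_m(\cW)$ we define
\[
\rk p=\tau(p),\qquad \deg p=\tau\big(p[\partial_jp,\partial_{\bar j}p]\big).
\]
Since $p(dp)p=0$, we have $d\tr p=2\tr(p(dp)p)=0$. So $\tr p(x)=\rk p$ almost everywhere.

The functional $\int\tr(a\,db\wedge dc)\wedge\omega^{n-1}$ is a cyclic $2$-cocycle on $\cW$, because $\int\tr(da\wedge db)\wedge\omega^{n-1}=0$ for all $a,b\in W$. By the pairing of cyclic cohomology with $K_0$ (\cite[Chapter III.3]{Co}), $\deg p$ depends only on the isomorphism class of the module $p\cW^m$. The same is true of $\rk p$.

\begin{definition}
A subsheaf of $E$ is a module $p\cW^m$, where $p\in P\Mat_m(\cW)P$ is an idempotent with $(1-p)(\db p)p=0$. The bundle $E$ is stable (respectively, semistable) if $\deg p<\mu\rk p$ (respectively, $\deg p\leq\mu\rk p$) for all subsheaves with $0<\rk p<r$. It is polystable if it is a finite direct sum of stable holomorphic bundles of the same slope.
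\end{definition}

The condition on $p$ says that $\db_E$ maps $p\cW^m$ into the forms fixed by $p$, so it depends only on the range of $p$. For a metric $h$, the $h$-orthogonal projection with the same range as $p$ is
\begin{equation}\label{eq:ph}
p_h=p\,(p+p^\dagger-1)^{-1}.
\end{equation}
It lies in $\cW$ when $p$ does.

\begin{lem}\label{lem:cw}
For every subsheaf and every metric $h$, we have $\deg p=\tau(p_hK_h)-\|\db p_h\|_{2,h}^2$.
\end{lem}
\begin{proof}
We may assume that $h$ is standard and $p=p_h$. Expanding $\nabla p=dp+[\vartheta,p]$ gives
\[
\tr(pF+p\,\nabla p\wedge\nabla p)=\tr(p\,dp\wedge dp)+d\tr(p\vartheta).
\]
Integrating against $\omega^{n-1}$, we get $\deg p=\tau(pK_h)+\tau(p[\nabla_jp,\nabla_{\bar j}p])$. For a subsheaf, $(\nabla_{\bar j}p)p=0$ and $p\nabla_{\bar j}p=\nabla_{\bar j}p$. Since $\nabla_jp=(\nabla_{\bar j}p)^*$, the last term is $-\|\db p\|_2^2$.
\end{proof}

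\section{The perturbed Hermite--Einstein equation}\label{sec:pert}

In this section we solve the equation
\begin{equation}\label{eq:pert}
K_h-\mu+\eps\log h=0,\qquad 0<\eps\leq1,
\end{equation}
on an arbitrary holomorphic bundle $E$. Following \cite{LT}, we first choose the standard metric so that there is a solution for $\eps=1$. Take any metric $\langle\ ,\ \rangle$, with mean curvature $K$, and declare $\langle\xi,e^{K-\mu}\eta\rangle$ to be standard. The original metric is then $h=e^{\mu-K}$, and it solves \eqref{eq:pert} with $\eps=1$. We keep this choice and put $\kappa=\|K_0-\mu\|_\infty$.

\subsection{A priori estimates}

\begin{lem}\label{lem:max}
Let $Q\in\End E$ be positive for a metric $h$. There are a point $x\in X$ and a state $\phi$ on the $C^*$-algebra $(\End\cE_x,\dagger)$ such that $\phi(Q)=\|Q\|_{\infty,h}$ and $\phi(\Box_hQ)\geq0$.
\end{lem}
\begin{proof}
Choose $x$ maximizing the norm of $Q(x)$, and a state which attains this norm. Parallel transport is unitary. So if we transport $Q$ back to $x$ along a geodesic and apply $\phi$, we obtain a real function with a maximum at $x$. Now add the second derivatives along an orthonormal basis of directions.
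\end{proof}

\begin{prop}\label{prop:apriori}
Let $h$ be a solution of \eqref{eq:pert}.
\begin{enumerate}
\item We have $\eps\|\log h\|_\infty\leq\kappa$ and $\tau(\log h)=0$.
\item If $\|\log h\|_\infty\leq\Lambda$, then each norm $\|h\|_{C^{k,\alpha}}$ is bounded in terms of $\Lambda$ and $k$, independently of $\eps$.
\end{enumerate}
\end{prop}
\begin{proof}
(1) The second assertion follows by applying $\tau$ to \eqref{eq:pert}. For the first, \eqref{eq:chern} gives
\begin{equation}\label{eq:boxh}
\begin{aligned}
-\Box h&=T_j^*hT_j+\re\big(h(K_0-K_h)\big),\\
-\Box h^{-1}&=T_jh^{-1}T_j^*-\re\big((K_0-K_h)h^{-1}\big),
\end{aligned}
\end{equation}
and $K_0-K_h=K_0-\mu+\eps\log h$. Apply Lemma \ref{lem:max} to $Q=h$ and the standard metric. Since $\phi(h)=\|h\|_\infty$, we have $\phi(ha)=\|h\|_\infty\phi(a)$ for all $a$, and $\phi(\log h)=\log\|h\|_\infty$. Hence $0\geq\phi(K_0-\mu)+\eps\log\|h\|_\infty$. The same argument with $Q=h^{-1}$ gives $\eps\log\|h^{-1}\|_\infty\leq\kappa$.

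(2) We first bound $T$. In this step, norms, adjoints and the order refer to $h$, and constants depend on $\Lambda$. Put $t^2=\|T_jT_j^\dagger\|_{\infty,h}$. By \eqref{eq:chern} and the Bianchi identity $\nabla_lF_{j\bar l}=\nabla_jK_h$,
\[
\nabla_l\nabla_{\bar l}T_j=\nabla^0_lF^0_{j\bar l}+[T_l,F^0_{j\bar l}]+\eps\nabla_j\log h .
\]
Here $\nabla_j\log h=\nabla_j^0\log h+[T_j,\log h]$, and $\nabla^0_j\log h$ is the derivative of $\log$ at $h$ in the direction $hT_j$. So the right side has norm at most $C(1+t)$. Commuting the two derivatives on the left produces only $[K_h,T_j]$ and a Ricci term. Thus $\|\Box_hT\|_\infty\leq C(1+t)$. The first order terms in $-\Box_h(T_jT_j^\dagger)$ have the form $aa^\dagger$, and therefore
\[
-\Box_h(T_jT_j^\dagger)\geq-C(1+t^2).
\]
Next, $\nabla_jh=T_jh$ and $\nabla_{\bar j}h=hT_j^\dagger$, so that
\[
-\Box_hh=T_jhT_j^\dagger+\re\big((K_0-K_h)h\big)\geq e^{-\Lambda}T_jT_j^\dagger-C .
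\]
Apply Lemma \ref{lem:max} to $Q=T_jT_j^\dagger+Dh$, where $D=(C+1)e^\Lambda$. The state satisfies $\phi(T_jT_j^\dagger)\geq t^2-De^\Lambda$. Hence
\[
0\geq-C(1+t^2)+(C+1)(t^2-De^\Lambda)-DC,
\]
and $t$ is bounded.

Now $h$ is bounded in $C^1$, and $\Box h$ is bounded by \eqref{eq:boxh}. Lemma \ref{lem:lin}(2) gives a bound in $C^{1,\alpha}$. Inversion and $\log$ are given by the holomorphic functional calculus in the Banach algebras $C^{k,\alpha}$. So a bound for $h$ in $C^{k+1,\alpha}$ bounds the right side of \eqref{eq:boxh} in $C^{k,\alpha}$, and hence bounds $h$ in $C^{k+2,\alpha}$.
\end{proof}

The last step also shows that solutions of class $C^{2,\alpha}$ are smooth.

\subsection{Existence of solutions}

For a metric $h=e^s$, we denote by $x$ and $y$ the operators of left and right multiplication by $s$ on $L^2$. They are bounded, self-adjoint and commute. For a smooth real function $f$, let $f^{[1]}(x,y)=(f(x)-f(y))/(x-y)$, with the value $f'$ on the diagonal. The derivative of $f(s)$ in a direction $\dot s$ is $f^{[1]}(x,y)\dot s$. This is clear for polynomials and follows in general by $C^1$ approximation of $f$. We also put
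\[
\Theta(u)=\frac{e^u-1}{u},
\]
which is a positive increasing function on $\mathbb R$.

\begin{theorem}\label{thm:pert}
Equation \eqref{eq:pert} has a smooth solution $h_\eps$ for every $\eps\in(0,1]$.
\end{theorem}
\begin{proof}
The set of $\eps$ for which there is a solution contains $1$. It is closed in $(0,1]$ by Proposition \ref{prop:apriori} and Lemma \ref{lem:lin}(2). To see that it is open, consider
\[
\Phi_\eps(h)=h^{1/2}(K_h-\mu+\eps\log h)h^{-1/2},
\]
which maps the metrics of class $C^{2,\alpha}$ smoothly to the self-adjoint part of $C^{0,\alpha}$. Let $h$ be a solution. Write a variation as $\dot h=h^{1/2}vh^{1/2}=hu$, so that $v=v^*$ and $u=u^\dagger$. Then $\dot T_j=\nabla_ju$, and the derivative of $\Phi_\eps$ is
\[
\mathcal Lv=-h^{1/2}(\nabla_{\bar j}\nabla_ju)h^{-1/2}+\eps\,\Theta(y-x)^{-1}v .
\]
This operator differs from $1+\Box$ by an operator which is bounded from $C^{1,\alpha}$ to $C^{0,\alpha}$. By Lemma \ref{lem:lin}(2), it is Fredholm of index zero. Moreover,
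\[
\tau(v\,\mathcal Lv)=\tau\big((\nabla_ju)^\dagger\nabla_ju\big)+\eps\,\tau\big(v\,\Theta(y-x)^{-1}v\big)>0\quad\text{for }v\neq0 .
\]
Hence $\mathcal L$ is invertible, and the implicit function theorem applies.
\end{proof}

\section{Hermite--Einstein metrics and stability}\label{sec:main}

We now study $h_\eps$ as $\eps\to0$, and prove the first main theorem.

\subsection{The spectral distribution of a solution}

Let $h=e^s$ be a metric. Let $\nu$ be the joint spectral measure of $x$ and $y$ for the vector $\db s$ in the Hilbert space of $(0,1)$-forms. For a smooth monotone function $f$, put
\[
I(f)=\int\Theta(x-y)\,|f^{[1]}(x,y)|\,d\nu .
\]

\begin{lem}\label{lem:energy}
If $f$ is increasing, then $\tau((K_h-K_0)f(s))=I(f)$. If $f$ is decreasing, this trace equals $-I(f)$. If $f$ is monotone with values in $[0,1]$ and $|f'|\leq2/w$, then
\begin{equation}\label{eq:energy}
(1-e^{-w/2})\max\big(\|\db f(s)\|_2^2,\ \|\db f(s)\|_{2,h}^2\big)\leq I(f).
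\end{equation}
\end{lem}
\begin{proof}
We have $T_j^*=(\nabla_{\bar j}h)h^{-1}=\Theta(x-y)\nabla_{\bar j}s$. By \eqref{eq:chern} and integration by parts,
\[
\tau((K_h-K_0)f(s))=\tau(T_j\nabla_{\bar j}f(s))=\int\Theta(x-y)f^{[1]}\,d\nu .
\]
Put $u=x-y$. The two squared norms in \eqref{eq:energy} are the integrals of $|f^{[1]}|^2$ and $e^u|f^{[1]}|^2$. Now $|f^{[1]}|\leq\min(2/w,1/|u|)$. Treating $|u|\leq w/2$ and $|u|\geq w/2$ separately, we find that $(1-e^{-w/2})|f^{[1]}|\leq\Theta(-|u|)$. Finally, $\max(1,e^u)\Theta(-|u|)=\Theta(u)$.
\end{proof}

From now on $h=h_\eps$ and $s=\log h_\eps$. Let $s_-$ and $s_+$ be the extreme points of the spectrum of $s$, and put $\ell=s_+-s_-$. Since $\tau(s)=0$, we have $\|s\|_\infty\leq\ell\leq2\kappa/\eps$. The next lemma is our substitute for finiteness of the rank.

\begin{lem}\label{lem:mass}
There is a constant $c>0$, independent of $\eps$, such that the spectral projections of $s$ for $(s_+-2,\infty)$ and for $(-\infty,s_-+2)$ both have trace at least $c$.
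\end{lem}
\begin{proof}
Let $m(t)$ be the trace of the spectral projection for $(t,\infty)$. For $0<w\leq1$, choose an increasing $f$ which is $0$ on $(-\infty,t]$ and $1$ on $[t+w,\infty)$, with $|f'|\leq2/w$. Since $\|K_h-K_0\|_\infty\leq2\kappa$, we have $I(f)\leq2\kappa\,m(t)$. By Lemma \ref{lem:lin}(1) and \eqref{eq:energy},
\[
m(t+w)^{2/q}\leq\|f(s)\|_q^2\leq Cw^{-1}m(t).
\]
So the numbers $m_i=m(t+1-2^{-i})$ satisfy $m_{i+1}\leq(C2^{i+1}m_i)^{q/2}$. As $q>2$, there is $c>0$, depending only on $C$ and $q$, such that $m_0<c$ forces $m_i\to0$. In that case $m(t+1)=0$, and so $s_+\leq t+1$ because $\tau$ is faithful. Taking $t=s_+-2$ proves the first claim. The second is proved in the same way, with decreasing functions.
\end{proof}

\subsection{The destabilizing subsheaf}

A sequence of values of $\eps$ will be called \emph{degenerating} if $\ell\to\infty$ and $\eps\ell$ converges to some $\eta\geq0$ along it. Fix such a sequence; its index is suppressed. Put $w=\sqrt\ell$. For large $\ell$, the interval $[s_-+2,s_+-2]$ contains at least $w/4$ disjoint closed intervals of length $3w$. We choose one of them, $[t,t+3w]$, whose spectral projection has trace at most $4r/w$. Let $f$ be a smooth decreasing function which is $1$ on $(-\infty,t]$ and $0$ on $[t+w,\infty)$, with $|f'|\leq2/w$. We set
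\begin{equation}\label{eq:ab}
a=f(s),\qquad b=1-a .
\end{equation}

\begin{prop}\label{prop:limit}
The norms $\|\db a\|_2$ and $\|\db a\|_{2,h}$ are bounded, and
\begin{equation}\label{eq:cov}
-\tau(sa)\geq c^2(\ell-4)/r,\qquad \tau(sb^2)\geq c^2(\ell-4)/r .
\end{equation}
Along a subsequence, $a$ converges in $L^2$ to a projection $p$. It defines a subsheaf with
\[
c\leq\rk p\leq r-c,\qquad \deg p-\mu\rk p\geq c^2\eta/r .
\]
\end{prop}
\begin{proof}
Let $\lambda$ be the spectral distribution of $s$ for $\tau$. It has mass $r$ and mean zero. So for an increasing function $\chi$,
\[
2r\,\tau(s\chi(s))=\iint(\xi-\xi')(\chi(\xi)-\chi(\xi'))\,d\lambda(\xi)\,d\lambda(\xi'),
\]
and the integrand is nonnegative. Take $\chi=-f$ or $\chi=(1-f)^2$, and keep only the pairs with one point in each of the two intervals of Lemma \ref{lem:mass}. This proves \eqref{eq:cov}.

Lemma \ref{lem:energy} and \eqref{eq:pert} give
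\begin{equation}\label{eq:slope}
\tau((K_0-\mu)a)-I(f)=-\eps\tau(sa)\geq c^2\eps(\ell-4)/r .
\end{equation}
In particular $I(f)\leq\kappa r$, and \eqref{eq:energy} bounds both norms of $\db a$. By Lemma \ref{lem:lin}(1), a subsequence converges to some $p\in\cW$, strongly in $L^2$ and weakly in $W$. Since $0\leq a\leq 1$ and $\tau(a-a^2)\leq4r/w\to0$, the limit is a projection. Lemma \ref{lem:mass} gives the bounds on its rank. By \eqref{eq:energy}, \eqref{eq:slope} and weak lower semicontinuity,
\[
\tau((K_0-\mu)p)-\|\db p\|_2^2\geq c^2\eta/r .
\]
In view of Lemma \ref{lem:cw}, it remains to show that $(1-p)(\db p)p=0$.

Write $\db a=Z_++Z_-$, where $Z_+$ is the spectral component for $x\geq y$. On that region $\Theta\geq1$ and $|f^{[1]}|\leq2/w$, so $\|Z_+\|_2^2\leq2I(f)/w\to0$. On the region $x<y$ we have $0\leq(1-f(x))f(y)\leq(1-f(x))f(x)$. Therefore, for any fixed bounded $(0,1)$-form $\zeta$,
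\[
|\langle\zeta,(1-a)Z_-a\rangle|\leq\|(a-a^2)\zeta\|_2\,\|\db a\|_2\to0 .
\]
Hence $\langle(1-a)\zeta a,\db a\rangle\to0$. On the other hand $(1-a)\zeta a\to(1-p)\zeta p$ in $L^2$, and $\db a\to\db p$ weakly. So $\langle\zeta,(1-p)(\db p)p\rangle=0$.
\end{proof}

\subsection{The correspondence}

We can now prove \eqref{eq:intro}.

\begin{theorem}\label{thm:main}
Let $X$ be a compact connected K\"ahler manifold, $G$ a compact Lie group acting by holomorphic isometries, and $\gamma$ a unitary $2$-cocycle on $\bbC[G]$. Let $E$ be a holomorphic vector bundle on $X_\gamma$.
\begin{enumerate}
\item $E$ admits a Hermite--Einstein metric if and only if it is polystable. All Hermite--Einstein metrics on $E$ have the same Chern connection.
\item $E$ is semistable if and only if $\inf_h\|K_h-\mu\|_{\infty,h}=0$.
\end{enumerate}
\end{theorem}
\begin{proof}
(1) Suppose that $E$ is stable. By Proposition \ref{prop:limit} there is no degenerating sequence, so $\ell$ is bounded as $\eps\to0$. By Proposition \ref{prop:apriori} and Lemma \ref{lem:lin}(2), a subsequence of $h_\eps$ converges smoothly to a metric with $K_h=\mu$. The polystable case follows by taking direct sums.

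Conversely, suppose that the standard metric is Hermite--Einstein. For a subsheaf with orthogonal projection $p$, Lemma \ref{lem:cw} gives $\deg p-\mu\rk p=-\|\db p\|_2^2\leq0$. If equality holds, then $\nabla p=0$ since $p$ is self-adjoint, and $p\in\ker\Box$ by Lemma \ref{lem:lin}(3). Write $1$ as a sum of minimal projections of $\ker\Box$. This decomposes $E$ into holomorphic bundles of slope $\mu$, each with a Hermite--Einstein metric and no nontrivial parallel projection. By what we have just shown, each summand is stable.

If $h=e^s$ is a second Hermite--Einstein metric, Lemma \ref{lem:energy} with $f(\xi)=\xi$ shows that $\nu=0$. Thus $s$ is parallel and $T=0$.

(2) If $E$ is semistable, Proposition \ref{prop:limit} excludes degenerating sequences with $\eta>0$. Hence $\|K_{h_\eps}-\mu\|_{\infty,h_\eps}\leq\eps\ell\to0$. Conversely, Lemma \ref{lem:cw} gives $\deg p-\mu\rk p\leq\|K_h-\mu\|_{\infty,h}\rk p$ for every $h$.
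\end{proof}

Classically, the second statement is due to Kobayashi \cite{Ko}, Jacob \cite{Ja} and Li--Zhang \cite{LZ}. It has the usual consequence.

\begin{cor}
If $n\geq2$ and $E$ is semistable, then $\int_X\big(\ch_1(E)^2-2r\ch_2(E)\big)\wedge\omega^{n-2}\geq0$.
\end{cor}
\begin{proof}
Identity \eqref{eq:c2} is algebraic, so it also holds for the trace-free parts $F^\circ=F-r^{-1}\tr F$ and $K_h^\circ$. It shows that the integral is a fixed positive multiple of $\|F^\circ\|^2_{2,h}-\|K_h^\circ\|_{2,h}^2$. The last norm can be made arbitrarily small.
\end{proof}

\section{Mumford stability on polarized deformations}\label{sec:pol}

In this section, $L$ is a $G$-equivariant holomorphic line bundle on $X$, with an invariant metric of curvature $g_{j\bar l}$. Thus $X$ is projective and $[\omega]=2\pi c_1(L)$. Let $S=\Delta\log\det(g_{j\bar l})$ be the scalar curvature and $\bar S$ its mean value.

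For $k\geq0$, let $M_k=M_k(E)$ be the space of invariant holomorphic sections of $\cE\otimes L^k$. For $E=B_\gamma$, the direct sum of these spaces is the cocycle twist
\[
R=\bigoplus_{k\geq0}\big(H^0(X,L^k)\otimes N\big)^G
\]
of the homogeneous coordinate ring. In general, $M=\bigoplus_kM_k$ is a graded right $R$-module.

\subsection{Counting holomorphic sections}

For $\sigma,\sigma'\in M_k$, the element $\int_X\sigma^*h\sigma'\,dV$ of $N$ is invariant, and hence a scalar. This defines an inner product on $M_k$. An orthonormal family for it is also orthonormal in the Hilbert $N$-module of all sections. For a bounded endomorphism $b$, we write $\|b\sigma\|_h^2=\int_X\tr((b\sigma)^*hb\sigma)\,dV$.

The following estimate is proved in Appendix \ref{app:bergman}. The important point is that it assumes no bound on $h$ itself, and only an $L^2$ bound on the full curvature.

\begin{prop}\label{prop:bergman}
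The spaces $M_k$ are finite dimensional. For each $\Lambda>0$ there is a sequence $o_k\to0$ with the following property. Let $h$ be a metric, and let $b\in\cM$ satisfy $0\leq b\leq1$ with respect to $h$. Assume that
\[
\|K_h\|_{\infty,h}\leq\Lambda,\qquad\|F\|_{2,h}\leq\Lambda,\qquad\min\big(\|\nabla b\|_{2,h},\|\nabla F\|_{2,h}\big)\leq\Lambda .
\]
Then every $h$-orthonormal basis $(\sigma_i)$ of $M_k$, $k\geq1$, satisfies
\[
\sum_i\|b\sigma_i\|_h^2\leq V\Big(\frac k\pi\Big)^n\Big(\tau(b^2)+\frac{\tau\big(b^2(K_h+S/2)\big)+o_k}{k}\Big).
\]
\end{prop}

\begin{lem}\label{lem:rr}
We have $\dim M_k=rV(k/\pi)^n\big(1+(\mu+\bar S/2)/k+O(k^{-2})\big)$.
\end{lem}
\begin{proof}
We use the Mishchenko--Fomenko index theorem \cite{MF}, in the form given in \cite{Sc}. It states that the Dolbeault operator twisted by the bundle $\cE\otimes L^k$ of finitely generated projective $N$-modules has an index in $K_0(N)$, whose trace is $\int_X\mathrm{Td}(X)e^{kc_1(L)}\ch(E)$. This integral has the stated expansion.

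The curvature of $\cE$ is bounded in norm. So the Bochner--Kodaira formula shows that, for large $k$, the Dolbeault Laplacian is at least $1$ in positive degrees. Consequently, the index is the class of the finitely generated projective module $H_k$ of all holomorphic sections.

If a row $\xi$ of elements of $H_k$ satisfies $g\xi=\xi\pi(g)$, then $\xi(u^\pi)^*$ is invariant. Thus $\xi$ has entries in $M_kN$. The entries of such rows span a dense subspace, so an orthonormal basis of $M_k$ is an $N$-basis of $H_k$. Hence the trace of the index is $\dim M_k$.
\end{proof}

For a graded submodule $\fS\subset M$ and large $k$, put
\[
\varrho_k(\fS)=\dim\fS_k/\dim M_k .
\]
Let $p_\fS\in\cM$ be the smallest projection which fixes every section in $\fS$.

\begin{lem}\label{lem:density}
The function $\tr p_\fS(x)$ is constant almost everywhere. The limit $\varrho(\fS)=\lim_k\varrho_k(\fS)$ exists and equals $\tau(p_\fS)/r$.
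\end{lem}
\begin{proof}
For any projection $p\in\cM$, Proposition \ref{prop:bergman} for the standard metric gives
\begin{equation}\label{eq:upper}
\dim\{\sigma\in M_k:p\sigma=\sigma\}\leq\sum_i\|p\sigma_i\|^2\leq V(k/\pi)^n\big(\tau(p)+O(1/k)\big).
\end{equation}
Hence $\limsup\varrho_k(\fS)\leq\tau(p_\fS)/r$.

Any $l$ homogeneous elements of $\fS$, of degrees $k_1,\dots,k_l$, define a holomorphic map $\varphi$ from $E'=\bigoplus_i\Gamma(L^{-k_i})$ to $E$. Let $p'$ and $p''$ be its kernel and range projections. By the polar decomposition, $\tau(p')+\tau(p'')=l$. Inequality \eqref{eq:upper} for $E'$ and $p'$ bounds the kernel of $\varphi:M_k(E')\to\fS_k$. Together with Lemma \ref{lem:rr}, this gives $\liminf\varrho_k(\fS)\geq\tau(p'')/r$.

For $t>0$, the graph of $t\varphi$ is a holomorphic subbundle of $E'\oplus E$ isomorphic to $E'$. Its degree is independent of $t$, so its orthogonal projection is bounded in $W$ by Lemma \ref{lem:cw}. As $t\to\infty$, these projections converge strongly to $p'\oplus p''$. Therefore $p''\in\cW$, and $\tr p''$ is constant. Since $p_\fS$ is the limit of an increasing sequence of such projections $p''$, both assertions follow.
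\end{proof}

\subsection{The algebraic criterion}

\begin{definition}\label{def:mumford}
The bundle $E$ is Mumford stable if every graded submodule $\fS\subset M$ with $0<\varrho(\fS)<1$ satisfies
\[
\limsup_{k\to\infty}k\big(\varrho_k(\fS)-\varrho(\fS)\big)<0 .
\]
It is Mumford semistable if the weak inequality holds for all such $\fS$.
\end{definition}

This condition depends only on the graded $R$-module $M$. If $\fS$ has a Hilbert polynomial $a_0(\fS)k^n+a_1(\fS)k^{n-1}+\cdots$, the inequality reads $a_1(\fS)/a_0(\fS)<a_1(M)/a_0(M)$. So for trivial $\gamma$ it is the usual slope stability. Our formulation avoids any Noetherian hypothesis on $R$.

\begin{theorem}\label{thm:mumford}
A holomorphic vector bundle on a polarized deformation $X_\gamma$ is stable if and only if it is Mumford stable, and semistable if and only if it is Mumford semistable. Hence it admits a Hermite--Einstein metric if and only if it is a direct sum of Mumford stable bundles of the same slope.
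\end{theorem}
\begin{proof}
Let $\fS$ be a graded submodule with $0<\varrho(\fS)<1$, and put $p=p_\fS$. For any metric $h$, the projection $p_h$ of \eqref{eq:ph} fixes $\fS$, and $\tr p_h=\tr p$ is constant. Apply Proposition \ref{prop:bergman} with $b=p_h$, using that $F$ is smooth, and divide by the formula of Lemma \ref{lem:rr}. We obtain
\begin{equation}\label{eq:test}
\limsup_kk\big(\varrho_k(\fS)-\varrho(\fS)\big)\leq r^{-1}\tau\big(p_h(K_h-\mu)\big).
\end{equation}
By Theorem \ref{thm:main}(2), semistability therefore implies Mumford semistability.

If $E$ is stable, we may take the standard metric to be Hermite--Einstein. Then $p$ is not parallel, since it would otherwise define a subsheaf of slope $\mu$. By Lemma \ref{lem:lin}(3), there is a self-adjoint $u\in\End E$ with $\tau(p\Box u)<0$. For $h=e^{tu}$, we have $K_h-\mu=t\Box u+O(t^2)$ and $p_h=p+O(t)$ in norm. So the right side of \eqref{eq:test} is negative for small $t>0$, and $E$ is Mumford stable.

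For the converse, return to the standard metric of Section \ref{sec:pert}. Suppose that there is a degenerating sequence, and let $b$, $t$, $w$, $p$ and $\eta$ be as in \eqref{eq:ab} and Proposition \ref{prop:limit}. The spaces
\[
\fS_k=\{\sigma\in M_k:p\sigma=\sigma\}
\]
form a graded submodule. We claim that
\begin{equation}\label{eq:claim}
\varrho_k(\fS)\geq\frac{\rk p}{r}+\frac{c^2\eta}{r^2k}+o(1/k).
\end{equation}

Fix $k$, and diagonalize the inner product of $h=h_\eps$ on $M_k$ with respect to the standard one. This gives $M_k=U\oplus U'$, where $\|\sigma\|_h^2\leq e^{t+2w}\|\sigma\|^2$ on $U$ and the reverse inequality holds on $U'$. Since $b=1$ on the spectral interval $[t+w,\infty)$ of $s$, every $\sigma\in U'$ satisfies
\[
\|\sigma\|_h^2-\|b\sigma\|_h^2\leq e^{t+w}\|\sigma\|^2\leq e^{-w}\|\sigma\|_h^2 .
\]
Therefore $(1-e^{-w})\dim U'\leq\sum_i\|b\sigma_i\|_h^2$ for an $h$-orthonormal basis $(\sigma_i)$ of $M_k$.

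Next, let $b'$ be the spectral projection of $s$ for $(t+3w,\infty)$. For $\sigma\in U$,
\[
\|b'\sigma\|^2\leq e^{-t-3w}\|\sigma\|_h^2\leq e^{-w}\|\sigma\|^2 .
\]
By the choice of the interval $[t,t+3w]$, we have $\|b'-b\|_2\to0$, and so $b'\to1-p$ in $L^2$. Hence every limit point of the subspaces $U$ in the Grassmannians of $M_k$ is contained in $\fS_k$. It follows that
\[
\dim M_k-\dim\fS_k\leq\limsup_{\eps}\sum_i\|b\sigma_i\|_h^2 .
\]

Proposition \ref{prop:bergman} applies along the whole sequence with a single $\Lambda$. Indeed, $K_h$ is bounded by Proposition \ref{prop:apriori}, $\|F\|_{2,h}$ by \eqref{eq:c2}, and $\|\nabla b\|_{2,h}$ by Proposition \ref{prop:limit}. Moreover, by \eqref{eq:pert} and \eqref{eq:cov},
\[
\tau(b^2K_h)\leq\mu\,\tau(b^2)-c^2\eps(\ell-4)/r .
\]
Finally, $b^2\to1-p$ in $L^2$ and $\tr p$ is constant. We conclude that
\[
\dim M_k-\dim\fS_k\leq V\Big(\frac k\pi\Big)^n\Big((r-\rk p)\Big(1+\frac{\mu+\bar S/2}{k}\Big)-\frac{c^2\eta}{rk}+\frac{o_k}k\Big).
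\]
Dividing by $\dim M_k$ proves \eqref{eq:claim}. Together with \eqref{eq:upper}, it shows that $\varrho(\fS)=\rk p/r\in(0,1)$. So $E$ is not Mumford stable, and if $\eta>0$ it is not Mumford semistable.

Now let $E$ be Mumford semistable. Then there is no degenerating sequence with $\eta>0$, so $\eps\ell\to0$, and $E$ is semistable by Theorem \ref{thm:main}(2). If $E$ is Mumford stable, there is no degenerating sequence at all. As in the proof of Theorem \ref{thm:main}, $E$ has a Hermite--Einstein metric and is polystable. A proper summand $E_1$ of slope $\mu$ would give a submodule $M(E_1)$ with $\varrho_k=\varrho+O(k^{-2})$, by Lemma \ref{lem:rr}. This is excluded, so $E$ is stable.
\end{proof}

\begin{remark}
The proof shows that $p=p_\fS$. Thus the destabilizing subsheaf produced by the continuity method is generated by holomorphic sections.
\end{remark}

\subsection{Examples}

We begin with two consequences of Theorem \ref{thm:main} which need no polarization.

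\begin{example}
Let $X=G$ be a complex torus with a flat metric, acting on itself by translations. Then $B_\gamma$ is a smooth noncommutative $2n$-torus, and every such torus arises in this way. Theorem \ref{thm:main} applies to all holomorphic structures on all finitely generated projective modules over it.
\end{example}

\begin{example}
If $\omega$ is K\"ahler--Einstein, then the twisted metric on $\Omega^{(1,0)}_\gamma$ is Hermite--Einstein by Example \ref{ex:cov}. So this bundle is polystable, against all subsheaves and not only the covariant ones. The holomorphic part of the twisted Levi-Civita connection of \cite[Section 6]{BG} is its unique Hermite--Einstein connection.
\end{example}

For toric deformations of polarized manifolds, the algebraic criterion can sometimes be checked at once.

\begin{cor}\label{cor:line}
Let $G$ be a torus and let $X$ be equivariantly polarized. Then $r\varrho(\fS)$ is an integer for every graded submodule $\fS\subset M$. In particular, every holomorphic bundle of rank one on $X_\gamma$ is stable and admits a Hermite--Einstein metric.
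\end{cor}
\begin{proof}
The ring $\bigoplus_kH^0(X,L^k)$ is a domain, graded by the weight lattice. Twisting multiplies products of weight vectors by nonzero scalars. Comparing leading terms for a total order on the lattice shows that $R$ is a domain. So if $a\in R$ is nonzero and homogeneous, then $\varrho(aR)=1$, and the range projection of $a$ is $1$ by Lemma \ref{lem:density}.

Any $l$ homogeneous elements of $\fS$ which are independent over $R$ generate a free submodule $\fS'$ with $\varrho(\fS')=l/r$. Hence $l\leq r$, and we may choose a maximal such family. For each homogeneous $\sigma\in\fS$, there is then a nonzero homogeneous $a$ with $\sigma a\in\fS'$. Thus $(1-p_{\fS'})\sigma a=0$, and so $(1-p_{\fS'})\sigma=0$. Therefore $p_\fS=p_{\fS'}$ and $r\varrho(\fS)=l$. If $r=1$, the condition in Definition \ref{def:mumford} is vacuous.
\end{proof}

\begin{example}[Instantons of rank one]
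Let $X=\mathbb{CP}^2$ with the Fubini--Study metric, $L=\mathcal O(1)$ and $G=\mathbb T^3$. The ring $R$ is generated by $z_j=x_j\otimes U_j$ for $j=0,1,2$. Here the $x_j$ are the homogeneous coordinates, and the $U_j\in N$ are unitaries with $U_iU_j=q_{ij}U_jU_i$. Assume that $q=q_{01}q_{12}q_{20}\neq1$, and consider the holomorphic map
\[
\varphi=(z_1-z_0,\ z_2-z_0):\Gamma(L)\oplus\Gamma(L)\to\Gamma(L^2).
\]
We claim that $\varphi\varphi^*$ is invertible. If it were not invertible at $x$, some representation of $N$ would contain a unit vector $\xi$ with $\bar x_jU_j^*\xi=\bar x_0U_0^*\xi$ for $j=1,2$. All the $x_j$ would then have the same nonzero modulus, and $\xi$ would be a common eigenvector of $U_0U_1^*$ and $U_0U_2^*$. This is impossible, since these unitaries commute up to the factor $q$.

Hence $E=\ker\varphi$ is a holomorphic vector bundle. With $H=c_1(L)$, its Chern character is
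\[
\ch(E)=2e^H-e^{2H}=1-H^2 .
\]
By Corollary \ref{cor:line}, $E$ has a metric with $K_h=0$. The curvature is a primitive $(1,1)$-form, so it is anti-self-dual, and it is nonzero because $\ch_2(E)\neq0$. We have obtained an instanton of rank one and charge one. No classical line bundle has this Chern character. This is a compact analogue of the abelian instantons of \cite{NS}; compare the algebraic constructions in \cite{KKO} and \cite{CLS}.
\end{example}

\appendix

\section{Linear analysis on \texorpdfstring{$X_\gamma$}{the deformed manifold}}\label{app:lin}

\begin{proof}[Proof of Lemma \ref{lem:lin}]
(1) Let $Y_j\subset C^\infty(X)$ be spanned by the eigenfunctions of $1+\Delta$ with eigenvalues in $[2^j,2^{j+1})$. Both $\dim Y_j$ and the ratio of the supremum norm to the $L^2$ norm on $Y_j$ grow at most like a power of $2^j$. By Proposition \ref{prop:N}(2), the invariant elements of $Y_j\otimes N$ take values in an invariant subspace $N_j\subset N$ of dimension at most $(\dim Y_j)^2$.

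For an orthonormal basis $(n_i)$ of $N_j$, the element $\sum_in_in_i^*$ is invariant, so it equals $\dim N_j$. Hence the operator norm on $N_j$ is at most $(\dim N_j)^{1/2}$ times the $L^2$ norm. Thus the space $(Y_j\otimes\Mat_m(N))^G$ is finite dimensional, and there are $C$ and $D$ such that its elements satisfy
\begin{equation}\label{eq:bern}
\|a_j\|_\infty\leq C2^{Dj}\|a_j\|_2 .
\end{equation}
Decompose $a=\sum_ja_j$ accordingly. Then $\|a_j\|_2\leq C2^{-j/2}\|a\|_W$, and the compactness of $W\subset L^2$ follows. Also,
\[
\|a_j\|_q\leq\|a_j\|_2^{2/q}\|a_j\|_\infty^{1-2/q}\leq C2^{Dj(1-2/q)-j/2}\|a\|_W,
\]
which is summable for $q$ close to $2$. Finally, $\nabla^0a=da+[\vartheta,a]$, and $\|\nabla^0a\|_2^2=2\|\db a\|_2^2$ for self-adjoint $a$.

(2) The scalar Schauder estimates for $\Delta$ extend to Banach space valued functions by composing with functionals of norm one. The same is true of the estimate $\|a-e^{-t\Delta}a\|_\infty\leq Ct^{\alpha/2}\|a\|_{C^{0,\alpha}}$. By \eqref{eq:bern}, the operator $e^{-t\Delta}$ on invariant continuous functions is a norm limit of finite rank operators. So the inclusion of $C^{0,\alpha}$ in $C^0$ is compact on invariant functions. The interpolation inequalities for H\"older norms give the other compactness statements.

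On invariant $\Mat_m(N)$-valued functions, $1+\Delta$ is an isomorphism from $C^{k+2,\alpha}$ to $C^{k,\alpha}$, with inverse given by the scalar Green kernel. The operator $\Box$ formed with $d+\vartheta$ differs from $\Delta$ by terms of order at most one. This gives the $C^{1,\alpha}$ estimate and shows that $1+\Box$ is Fredholm of index zero. It is injective, since $2\tau(a^*\Box a)=\|\nabla^0a\|_2^2$. It commutes with $a\mapsto PaP$ and with the adjoint, so it restricts to an isomorphism on endomorphisms of $\cE$ and on their self-adjoint part.

(3) By (2), $\Box$ is Fredholm of index zero, and $u$ is smooth whenever $\Box u$ is smooth. Its kernel consists of the parallel elements. Its range is orthogonal to the kernel, so $\End E=\ker\Box\oplus\Box(\End E)$. Since $\End E$ is dense in $L^2$, the orthogonal complement of $\Box(\End E)$ in $L^2$ is $\ker\Box$.
\end{proof}

\section{The Bergman kernel estimate}\label{app:bergman}

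We prove Proposition \ref{prop:bergman}. We may assume that $h$ is standard, since all constants below depend only on $X$, $L$, $r$ and $\Lambda$. Let $(\sigma_i)$ be a finite orthonormal family in $M_k$.

\subsection{A rough bound}

For $\xi_i\in L^2(N)$, the sum $\sigma=\sum_i\sigma_i\xi_i$ is a holomorphic section of the Hilbert bundle $(\cE\otimes_NL^2(N))\otimes L^k$. Its squared $L^2$ norm is $\sum_i\|\xi_i\|_2^2$. Bochner's formula gives $\Delta|\sigma|^2\leq(nk+\Lambda)|\sigma|^2$. By the scalar mean value inequality on balls of radius comparable to $k^{-1/2}$, we get $|\sigma(x)|^2\leq Ck^n\sum_i\|\xi_i\|_2^2$. This bounds the norm of the row $(\sigma_i(x))_i$. In other words,
\begin{equation}\label{eq:rough}
\sum_i\sigma_i(x)\sigma_i(x)^*\leq Ck^n .
\end{equation}
Taking the trace and integrating shows that $M_k$ is finite dimensional; for $k=0$, use this argument with $k^n$ replaced by $1$. From now on $(\sigma_i)$ is a basis. By \eqref{eq:rough}, it is enough to consider large $k$.

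\subsection{A reproducing formula}

Near each $x\in X$, choose a holomorphic chart $\psi_x$ with $\psi_x(0)=x$, and a holomorphic frame of $L$ with squared norm $e^{-\phi}$, such that
\[
\phi(z)=|z|^2+\phi_4(z)+O(|z|^5),
\]
where $\phi_4$ is a polynomial of bidegree $(2,2)$. These are the usual K\"ahler normal coordinates to fourth order. They can be chosen to depend smoothly on $x$ in each set of a finite open cover. We fix a subordinate partition of unity. The symbol $\int_X^*$ denotes integration against $dV(x)$, performed piece by piece with the corresponding charts. For small $z$, the map $x\mapsto\psi_x(z)$ is a diffeomorphism on each piece, and it is $O(|z|)$-close to the identity in $C^1$.

Trivialize $\cE$ over the chart by parallel transport along the rays $\rho\mapsto\psi_x(\rho z)$, and trivialize $L^k$ by the holomorphic frame. Then $\sigma_i$ becomes a function $f_i(z)\in\cE_x$, and the curvature of $\cE$ has components $\hat F_{j\bar l}(z)\in\End\cE_x$. Define the self-adjoint element
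\[
\cA(z)=\int_0^12\rho\,\hat F_{j\bar l}(\rho z)\,z^j\bar z^l\,d\rho .
\]
On the disc $\rho e^{i\theta}\mapsto\rho e^{i\theta}z$ we have $F(\partial_\rho,\partial_\theta)=-2i\rho F_{j\bar l}z^j\bar z^l$. So in this gauge $\nabla_\rho=\partial_\rho$ and $\nabla_\theta=\partial_\theta-i\cA(\rho e^{i\theta}z)$. The Cauchy--Riemann equation $\nabla_\rho f_i+i\rho^{-1}\nabla_\theta f_i=0$ becomes
\[
\partial_\rho f_i+i\rho^{-1}\partial_\theta f_i=-\rho^{-1}\cA f_i .
\]
Let $w_0(z)$ be the multiple of $e^{-k|z|^2}$ on the ball $|z|<k^{-2/5}$ which has Lebesgue integral one, extended by zero. We average the last equation over $\theta$, integrate over $0<\rho<1$, and then integrate against $w_0$. The result is
\begin{equation}\label{eq:repro}
f_i(0)=\int(w_0+w_1\cA)f_i\,dz,\qquad w_1(z)=\int_1^\infty w_0(uz)u^{2n-1}\,du .
\end{equation}

Put $J=e^{k\phi}/\det(g_{j\bar l})$, so that $J^{-1}dz$ is the measure defining the $L^2$ norm in the chart. With $D=\partial_j\partial_{\bar j}$, we have $\det(g_{j\bar l})=1+D\phi_4+O(|z|^3)$ and $S(x)=-D^2\phi_4$. The Gaussian means of $k\phi_4$ and $D\phi_4$ are $D^2\phi_4/2k$ and $D^2\phi_4/k$. So, up to errors decaying faster than any power of $k$,
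\begin{equation}\label{eq:gauss}
\begin{gathered}
\int w_0^2J\,dz=\Big(\frac k\pi\Big)^n\Big(1+\frac{S(x)}{2k}+O(k^{-3/2})\Big),\qquad \int w_1|z|^2dz=\frac n{2k},\\
w_0J=\Big(\frac k\pi\Big)^n\big(1+O(k|z|^4+|z|^2)\big),\qquad 0\leq w_1\leq C|z|^{-2n}e^{-3k|z|^2/4}.
\end{gathered}
\end{equation}
The pointwise statements hold on the ball $|z|<k^{-2/5}$, which supports $w_0$ and $w_1$.

\subsection{The curvature term}

For each fixed small $z$, we claim that
\begin{equation}\label{eq:A}
\int_X^*\tr\cA(z)^2\leq C|z|^4,\qquad \int_X^*\tr\big(b(x)^2\cA(z)\big)=z^j\bar z^l\int_X^*\tr(b^2F_{j\bar l})+O(|z|^3).
\end{equation}
The first estimate follows from $\|F\|_2\leq\Lambda$, by the change of variable $x\mapsto\psi_x(\rho z)$.

For the second, suppose first that $\|\nabla F\|_2\leq\Lambda$. Integrating along the ray and changing variables in the same way, we see that $\hat F_{j\bar l}(\rho z)-\hat F_{j\bar l}(0)$ has norm $O(|z|)$ in $L^2(dV\otimes\tr)$. This proves the claim in that case.

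Suppose instead that $\|\nabla b\|_2\leq\Lambda$. Then, for the same reason, $b(x)^2$ differs by $O(|z|)$ in $L^2$ from the parallel transport of $b^2(\psi_x(\rho z))$. After this replacement, we are integrating components of the scalar form $\tr(b^2F)$ at the point $\psi_x(\rho z)$. This form is bounded in $L^1$. The change of variable $x\mapsto\psi_x(\rho z)$ alters the Jacobian, the partition of unity and the coordinate frame by $O(|z|)$. So the claim holds in this case too.

\subsection{Conclusion of the proof}

Fix $0<\delta<1$. Write $w_1=w_{\rm in}+w_{\rm out}$, where $w_{\rm in}$ is the restriction of $w_1$ to $|z|<\delta k^{-1/2}$. By \eqref{eq:repro}, $b\sigma_i(x)=u_i+v_i$, where
\[
u_i=b(x)\int(w_0+w_{\rm out}\cA)f_i\,dz,\qquad v_i=b(x)\int w_{\rm in}\cA f_i\,dz .
\]
We put $\|v\|^2=\int_X^*\sum_i\tr(v_iv_i^*)$, and define $\|u\|$ similarly. On the support of $w_{\rm in}$, \eqref{eq:rough} gives $\sum_if_if_i^*\leq Ck^n$. By Minkowski's inequality, \eqref{eq:gauss} and \eqref{eq:A},
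\begin{equation}\label{eq:v}
\|v\|\leq Ck^{n/2}\int w_{\rm in}|z|^2dz\leq C\delta^2k^{n/2-1}.
\end{equation}

The sections $\sigma_i$ are orthonormal over $N$. So the map $(n_i)\mapsto\sum_if_in_i$, into the Hilbert $N$-module of functions on the ball with the measure $J^{-1}dz$, is a contraction. This gives Bessel's inequality
\[
\sum_i\Big(\int\Psi f_i\,dz\Big)\Big(\int\Psi f_i\,dz\Big)^*\leq\int\Psi\Psi^*J\,dz
\]
for kernels $\Psi$ with values in $\End\cE_x$. Taking $\Psi=w_0+w_{\rm out}\cA$, we find that
\[
\|u\|^2\leq\int_X^*\int\Big(w_0^2\tr b^2+2w_0w_{\rm out}\tr(b^2\cA)+w_{\rm out}^2\tr\cA^2\Big)J\,dz .
\]
We evaluate the three terms with \eqref{eq:gauss} and \eqref{eq:A}. The first is
\[
V(k/\pi)^n\big(\tau(b^2)+\tau(b^2S)/2k+O(k^{-3/2})\big).
\]
In the second, $w_{\rm out}$ is radial, so $z^j\bar z^lF_{j\bar l}$ may be replaced by $|z|^2K_h/n$. Since $\int w_{\rm out}|z|^2dz=n/2k+O(\delta^2/k)$, this term is
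\[
V(k/\pi)^n\big(\tau(b^2K_h)/k+O(\delta^2/k)+O(k^{-3/2})\big).
\]
The third is at most $C\int w_{\rm out}^2|z|^4e^{k|z|^2}dz\leq C_\delta k^{n-2}$.

In particular, $\|u\|\leq Ck^{n/2}$ once $k$ is large in terms of $\delta$. Combining these estimates with \eqref{eq:v}, we obtain, for such $k$,
\[
\sum_i\|b\sigma_i\|^2\leq(\|u\|+\|v\|)^2\leq V\Big(\frac k\pi\Big)^n\Big(\tau(b^2)+\frac{\tau(b^2(K_h+S/2))+C\delta^2+C_\delta k^{-1/2}}{k}\Big).
\]
The constant $C$ does not depend on $\delta$, and $\delta$ is arbitrary. This proves Proposition \ref{prop:bergman}. \qed

\end{document}
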